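# Stable models of étale covers of curves in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a non-isotrivial hyperbolic curve over a local or global field of characteristic $p>0$. We show that, after a finite separable extension, every model of $X$ is dominated by the stable model of a tame étale cover. This solves the problem of resolution of nonsingularities over these fields. As an application, the fundamental group of a non-isotrivial projective hyperbolic curve over $\mathbb F_q((t))$ determines the topological space underlying its Berkovich analytification.

Let $X$ be a smooth projective geometrically connected curve over the function field $K$ of a Dedekind scheme $S$. Liu [Liu] proved that a finite cover $Y\to X$ with $g(Y)\ge2$ has, after a finite separable extension of $K$, a minimal extension to a finite morphism of semi-stable models. For a Galois cover with group $G$ this is $\mathcal Y\to\mathcal Y/G$, where $\mathcal Y$ is the stable model of $Y$.

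Each étale Galois cover therefore singles out a semi-stable model of $X$, and we can ask which models are obtained. In residue characteristic $0$, only the stable model occurs. In residue characteristic $p$, wild ramification along the special fiber creates new components. *Resolution of nonsingularities* is the assertion that every possible component is created in this way.

The problem was posed by Tamagawa [Tam3], for closed points of the stable fiber. He solved it in mixed characteristic when the residue field is algebraic over $\mathbb F_p$. The form involving all models was proved by Lepage [Lep] for $p$-adic Mumford curves, and by Mochizuki and Tsujimura [MT] for all hyperbolic curves over $p$-adic local fields. In equal characteristic, Tamagawa [Tam2], following Pop–Saïdi [PS] and Raynaud [Ray3], showed that a non-isotrivial curve has covers with bad reduction. To our knowledge, it was not known that the new singularities can be placed above a prescribed point, even on the stable model.

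Call a marked curve *isotrivial* if it comes from $\overline{\mathbb F}_p$ after extension of scalars.

**Theorem 0.1** (Theorem 5.3). *Suppose that $S$ has characteristic $p>0$ and finite residue fields at its closed points. Let $P\subset X(K)$ be finite, with $2g(X)-2+|P|>0$. The following are equivalent.*

1. *$(X,P)$ is not isotrivial.*
2. *For every model $\mathcal X$ of $X$ there is, after a finite separable extension of $K$, a Galois cover $Y\to X$ with $g(Y)\ge2$, étale outside $P$ and tame above $P$, whose stable model dominates $\mathcal X$.*

In particular, when $P$ is empty, the models $\mathcal Y/G$ of a non-isotrivial curve are cofinal among all its models. As in [Lep] and [MT], this has an anabelian consequence.

**Theorem 0.2** (Theorem 6.1). *Let $X_1,X_2$ be non-isotrivial smooth projective geometrically connected curves of genus at least $2$ over local fields of characteristic $p$. Every isomorphism of profinite groups $\pi_1(X_1)\to\pi_1(X_2)$ induces a homeomorphism $X_1^{\rm an}\to X_2^{\rm an}$, and matches the decomposition groups of corresponding points.*

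The proofs in [Lep] and [MT] attach a differential form to a $\mathbb Z_p(1)$-torsor and find new components near its zeros. A dimension count over $\mathbb Q_p$ then places the zeros. We borrow this outline, but neither step is available as it stands. In characteristic $p$ the torsors under $\mu_{p^n}$ are not étale, and the forms that we attach to Artin–Schreier–Witt towers can only be combined with coefficients in $\mathbb F_p$.

We therefore replace $\mathbb Z_p$ by the group ring $\mathbb F_p[\mathbb Z^2]$ of an infinite topological cover. We construct on this cover a tower whose limiting form tends to zero at infinity and is defined over a finite extension of $K$. We then show that this form decays at most exponentially, so that its translates are numerous enough for a dimension count. The construction uses generic characters in the manner of Raynaud [Ray1] and Tamagawa [Tam1], and a trivialization of a Frobenius module in the manner of Anderson [And].

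Section 1 gives a local criterion for the appearance of new components. The infinite cover is constructed in Section 2, and the limiting form in Section 3. Section 4 contains the decay estimate and the dimension count. Theorems 0.1 and 0.2 are proved in Sections 5 and 6.

**Convention.** Curves over fields, other than special fibers and their open subsets, are smooth, projective and geometrically connected. Up to Corollary 5.2, $K$ is a local field of characteristic $p$, with ring of integers $\mathcal O$, uniformizer $\pi$ and residue field $k$. We write $\mathbb K$ for its completed algebraic closure, and we replace $K$ by finite extensions when needed. The letters $F$ and $C$ denote the absolute Frobenius and the Cartier operator.

## 1. Splitting over discs

For a curve $Y/\mathbb K$ of genus at least $2$, let $\Sigma(Y)\subset Y^{\rm an}$ be the skeleton of its stable model. Its complement is a disjoint union of open discs. The quotient of a semi-stable model by a finite group is semi-stable ([Ray2], Prop. 5). So if $Z\to Y$ is Galois, the image of $\Sigma(Z)$ contains $\Sigma(Y)$, and each vertex of $\Sigma(Y)$ is the image of a vertex of $\Sigma(Z)$.

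If $D=\{|z|\le1\}$ is a closed disc and $x\in D(\mathbb K)$, we write $D(x,\rho)$ for the open disc with center $x$ and radius $\rho\in|\mathbb K^\times|$, $\rho\le1$.

**Lemma 1.1.** *Let $Z\to Y$ be a connected étale Galois cover. Let $D\subset Y^{\rm an}$ be a closed disc whose inverse image does not meet $\Sigma(Z)$. For fixed $\rho$, if the cover splits over one disc $D(x,\rho)$, then it splits over all of them.*

*Proof:* The disc $D$ lies in $B=B'/H$, where $B'$ is a component of $Z^{\rm an}\setminus\Sigma(Z)$ and $H$ is its stabilizer. Identify $B'$ with the open unit disc. For $1\neq\sigma\in H$, the function $\sigma(y)-y$ has no zero, so it has a constant absolute value $\epsilon_\sigma$. Put $\epsilon_1=0$.

The function $u=\prod_\sigma\sigma(y)$ identifies $B$ with the open unit disc, and $|u(y)-u(y')|=\prod_\sigma|y-\sigma(y')|$. Hence the inverse image of the open disc with center $u(y')$ and radius $\prod_\sigma\max(\rho',\epsilon_\sigma)$ is the union of the open discs with centers $\sigma(y')$ and radius $\rho'$. The cover splits over this disc if and only if $\rho'\le\epsilon_\sigma$ for all $\sigma\ne1$. This condition does not involve $y'$. Finally, the open immersion $D\to B$ multiplies all distances by one constant. ∎

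For a Witt vector $x=(x_0,x_1,\dots)$ of analytic functions, put
$$\|x\|_n=\max_{i\le n}\|x_i\|^{1/p^i},\qquad d_nx=\sum_{i=0}^n x_i^{p^{n-i}-1}dx_i .$$
The first is an ultrametric norm on vectors of length $n+1$. The second is Serre's additive map [Ser]. It satisfies $d_nF=0$, $Cd_n=d_{n-1}$ for $n\ge1$, and $d_n([c]x)=c^{p^n}d_nx$ for a constant $c$.

**Lemma 1.2.** *Let $f\in W_{n+1}(\mathcal O(D))$, with $\|f\|_n^{p^n}\le Q$ and $Q>1$. Write $d_nf=\eta\,dz$, and let $\rho\le Q^{-1/2}$. The torsor $Fy-y=f$ splits over $D(x,\rho)$ if and only if $|\eta(x)|\rho\le1$.*

*Proof:* We can suppose that $z(x)=0$. Subtracting the constant vector $f(x)$ changes neither the torsor, nor $\eta$, nor the bound. So we can suppose that every $f_i$ vanishes at $x$. Then $\eta(x)=f_n'(0)$. On $D(x,\rho)$ we have
$$|f_i|<Q^{1/p}\rho\le1\quad(i<n),\qquad |f_n-\eta(x)z|<Q\rho^2\le1.$$
Thus $f=V^n[\eta(x)z]+g$, where all coordinates of $g$ have absolute value less than $1$. Since $g=(F-1)(-\sum_jF^jg)$, our torsor is induced from $y^p-y=\eta(x)z$ by the inclusion $\mathbb Z/p\subset\mathbb Z/p^{n+1}$. The latter torsor splits exactly when $|\eta(x)|\rho\le1$. ∎

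## 2. A periodic cover

Let $X/K$ be non-isotrivial of genus at least $2$. A *theta graph* is the union of three paths with the same two distinct ends and disjoint interiors.

**Lemma 2.1.** *After replacing $X$ by an étale cover, we can suppose that the components of its stable fiber are smooth of genus at least $2$, and that the dual graph $\mathcal G$ contains the disjoint union $\Xi$ of a theta graph and two cycles.*

*Proof:* We first find a cover with singular stable fiber. Otherwise every étale Galois cover $Y\to X$, say with group $G$, has a smooth stable model $\mathcal Y$. Let $I\subset G$ be the subgroup acting trivially on the special fiber. The special fiber of $\mathcal Y\to\mathcal Y/I$ is radicial, so $g(Y)=g(Y/I)$ and $I=1$. By purity, $\mathcal Y\to\mathcal Y/G$ is étale. Hence the specialization map of geometric fundamental groups is an isomorphism. By [Tam2], Theorem 0.3, this cannot happen when a non-isotrivial curve specializes to a curve over $\overline{\mathbb F}_p$.

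Suppose now that the stable fiber is singular, and let $\ell\ne p$ be a prime. The pro-$\ell$ fundamental group of each component, punctured at its nodes, injects into that of $X_{\mathbb K}$. On a large enough Galois $\ell$-cover, therefore, every component has genus at least $2$ and valence at least $4$. A cover of the dual graph removes the loops.

A graph without loops and without theta subgraph has only edges and cycles as blocks, so it has a vertex of valence at most $2$. Our graph thus contains a theta subgraph. Its first Betti number is at least $3$, so it has a connected cover of degree $3$ which splits over this subgraph. This cover contains $\Xi$. ∎

**Lemma 2.2.** *Let $Z$ be a proper closed subset of a semi-abelian variety $G$ over $\overline{\mathbb F}_p$. For $N$ prime to $p$, the proportion of the points of a coset of $G[N]$ that lie in $Z$ is $O(1/N)$, uniformly in the coset.*

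*Proof:* Suppose that $G$ is abelian of dimension $b$, and enlarge $Z$ to a divisor. The coset is $[N]^{-1}(y)$ for some $y$. Choose $b-1$ hyperplane sections through $y$ whose common intersection with $[N](Z)$ is finite. Their inverse images cut $Z$ in $O(N^{2b-2})$ points, which proves this case.

In general, outside a divisor of the abelian quotient, $Z$ meets each torus fiber inside the zero set of a nonzero Laurent polynomial of bounded degree. Such a polynomial vanishes on a proportion $O(1/N)$ of any coset of the $N$-torsion of the torus. ∎

**2.3. Choice of a character.** From now on $X$ is as in Lemma 2.1, with genus $g$ and split stable model $\mathcal X$. Give each edge of $\mathcal G$ the thickness of its node as length. This defines a positive definite pairing on $H_1(\mathcal G,\mathbb Z)$.

Let $J$ be the Jacobian of $X$, and $\mathcal J$ the semi-abelian scheme of line bundles on $\mathcal X$ of degree $0$ on every component. We use the following standard facts ([BL], [BR]); signs will not matter.

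- The quotient $J(\mathbb K)/\mathcal J(\mathcal O_{\mathbb K})$ is $H_1(\mathcal G,\mathbb Q)/H_1(\mathcal G,\mathbb Z)$.
- A character $\zeta:H_1(\mathcal G,\mathbb Z)\to\mathbb K^\times$ defines a line bundle $L_\zeta$, depending analytically on $\zeta$. Its image in the quotient is the valuation of $\zeta$, read through the pairing.
- For $N$ prime to $p$, the image of $L\in J[N]$ is $c/N$, where $c\in H_1(\mathcal G,\mathbb Z/N)$ records the monodromy around the nodes of the $\mu_N$-torsor attached to $L$. Every $c$ occurs.

Put $H=H_1(\Xi,\mathbb Z)\simeq\mathbb Z^4$. Let $\Gamma_0\simeq\mathbb Z^4$ be the image of $H_1(\mathcal G,\mathbb Z)$ in $\operatorname{Hom}(H,\mathbb Z)$. Let $\Lambda_N\subset J[N]$ be the subgroup whose monodromy is supported on $\Xi$.

For a vertex $v$, let $X_v$ be the corresponding component and $g_v$ its genus. Let $U_v$ be the complement in $X_v$ of the $n_v\in\{0,2,3\}$ nodes belonging to $\Xi$. Restriction gives a surjective homomorphism
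$$\Lambda_N\to H^1(U_{v,\bar k},\mu_N),\qquad L\mapsto L_v.$$
The *Hasse–Witt invariant* of $L_v$ is the dimension of the Frobenius-semisimple part of the corresponding eigenspace in $H^1(\mathcal O)$ of the compactified cover.

**Proposition 2.4.** *For $a$ large and $N=p^a-1$, there is $L\in\Lambda_N$ with the following properties.*

*(a) If $L'=L^{\pm p^i}\otimes L_\zeta$ with $\zeta\in\operatorname{Hom}(\Gamma_0,\mathcal O_{\mathbb K}^\times)$, then $F:H^1(X_{\mathbb K},L')\to H^1(X_{\mathbb K},L'^{\,p})$ is bijective.*

*(b) Each $L_v$ is nontrivial and is ramified at all $n_v$ punctures. The Hasse–Witt invariants of $L_v^{\pm1}$ are $g_v-1$ if $n_v=0$, and $g_v$ otherwise.*

*(c) One of the $L_v$ has order $N$.*

*Proof:* We count the elements of $\Lambda_N$ for which each property fails.

(a) By [Ray1], Théorème 4.1.1, the line bundles of degree $0$ on which $F$ is not bijective form a proper Zariski closed subset $\Theta$ of $J_{\mathbb K}$. Fix a basis of $H$. For $c\in H$ with coordinates in $[0,N)$, put $\zeta_c(\gamma)=\pi^{\langle c,\gamma\rangle/N}$. The elements of $\Lambda_N$ are the $L_{\zeta_c}\otimes L_0$, where for each $c$ the element $L_0$ runs through a coset of $\mathcal J(\mathcal O_{\mathbb K})[N]$.

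Choose a closed polyannulus $T$ in $\operatorname{Hom}(\Gamma_0,\mathbb G_m)^{\rm an}$, independent of $N$, containing the products of all the $\zeta_c$ with all unit characters. Let $U$ be the generic fiber of a nonempty formal affine open subscheme of $\mathcal J$. Since $U$ is Zariski dense in $J$, there is a nonzero function
$$\theta=\sum_{\gamma\in\Gamma_0}\theta_\gamma\,\zeta(\gamma),\qquad\theta_\gamma\in\mathcal O(U),$$
on $T\times U$ which vanishes on the inverse image of $\Theta$.

Only finitely many $\gamma$ can maximize $\|\theta_\gamma\|\,|\zeta(\gamma)|$ at a point of $T$. So the maximum at $\zeta_c$ is unique unless $c/N$ lies on one of finitely many fixed affine hyperplanes. For these finitely many $\gamma$, we have $L_0\in U$ and $|\theta_\gamma(L_0)|=\|\theta_\gamma\|$ unless $L_0$ reduces into a fixed proper closed subset of $\mathcal J_{\bar k}$. Outside these exceptions, $\theta(\zeta_c\zeta,L_0)\ne0$ for every unit character $\zeta$.

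By Lemma 2.2, the exceptions form a proportion $O(1/N)$ of $\Lambda_N$. The $2a$ maps $L\mapsto L^{\pm p^i}$ permute $\Lambda_N$, so (a) fails for a proportion $O(a/N)$.

(b) We use [Tam1], Theorem 0.5. It says that the average of the Hasse–Witt invariants over $H^1(U_{v,\bar k},\mu_N)$ tends, as $a\to\infty$, to $g_v-1$ if $n_v\le1$ and to $g_v$ if $n_v\ge2$. The invariants are bounded. It therefore suffices to show that, for a proportion of the characters tending to $1$, the invariant is at most this limit.

Such a proportion of the characters are nontrivial and ramified at every puncture. For them the eigenspace has dimension $g_v-1+\sum_j a_j/N$, where the $a_j\in(0,N)$ are the local exponents. This settles the cases $n_v=0,2$.

Let $n_v=3$. The invariant is unchanged when the character is raised to the power $p$, and this operation rotates the $a$ base-$p$ digits of each $a_j$. With probability tending to $1$, the integers $a_1$ and $a_2$ have a zero digit in the same position. Rotate it to the top. Then $a_1+a_2<N$, so $\sum a_j=N$ and the eigenspace has dimension $g_v$.

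(c) For a fixed $v$, the proportion of $L$ for which $L_v$ has order $N$ is at least $\prod_{\ell\text{ prime}}(1-\ell^{-4})>1/2$. ∎

**2.5. Cohomology of the periodic cover.** Let $Y\to X$ be the torsor under $\Delta=\mu_N$ defined by $L$. After extending $K$, the normalization $\mathcal Y$ of $\mathcal X$ in $Y$ is an admissible cover of $\mathcal X$. Let $\psi$ be the tautological character of $\Delta$. Let $e\in\mathbb Z_p[\Delta]$ be the idempotent of the set $\Psi$ of characters $\psi^{\pm p^i}$.

Let $\Gamma$ be a nonzero torsion-free quotient of $\Gamma_0$. It defines a cover $\widetilde{\mathcal G}\to\mathcal G$, hence $\Gamma$-torsors of formal schemes $\widetilde{\mathcal X}\to\mathcal X$ and $\widetilde{\mathcal Y}\to\mathcal Y$. By (c), $\widetilde{\mathcal Y}$ is geometrically connected. Denote its generic fiber by $\widetilde Y$. Let $R=K\langle\Gamma\rangle$ be the completed group algebra. Unit balls are marked by ${}^\circ$. Define $\sigma(\sum c_\gamma\gamma)=\sum c_\gamma^p\gamma$.

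Cover $\mathcal X$ by two formal affine open subschemes. Let $U_1,U_2\subset\widetilde Y$ be their inverse images. Define:

- $A^0$, the space of pairs of functions on $U_1$ and $U_2$ that tend to zero at infinity;
- $A^1$, the space of such functions on $U_1\cap U_2$;
- $B^0$ and $B^1$, the analogous spaces of differential forms, normed by the dualizing sheaf $\omega_{\widetilde{\mathcal Y}/\mathcal O}$.

Write $\delta$ for the Čech differential. Functions on the special fiber of $\widetilde{\mathcal Y}$ are constant, so $\delta:A^0\to A^1$ is an isometry onto its image. For the same reason $\delta$ preserves the norms $\|\cdot\|_n$ of Witt vectors over $\mathbb K$: scale by a Teichmüller element and reduce.

The unit balls of these two complexes are the Čech complexes of $\mathcal P$ and $\omega\otimes\mathcal P$, where $\mathcal P$ is the line bundle on $\mathcal Y\widehat\otimes R^\circ$ attached to the $\Gamma$-torsor. On each closed fiber over $R^\circ$, the idempotent $e$ kills $H^0(\mathcal P)$, because $\Delta$ acts trivially on constants. Cohomology and base change, together with duality, give sequences
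$$0\to eA^0\to eA^1\to M\to0,\qquad 0\to E\to eB^0\to eB^1\to0 \tag{1}$$
which are exact on unit balls. The $R^\circ$-modules $M^\circ$ and $E^\circ$ are finite projective and commute with base change. Each eigenspace of $\Delta$ in $M^\circ$ has rank $g-1$.

The Serre duality pairing $\langle\ ,\ \rangle:M\times E\to K$ has norm at most $1$, and $(\chi,\omega)\mapsto\sum_\gamma\langle\gamma\chi,\omega\rangle\gamma$ is a perfect pairing $M^\circ\times E^\circ\to R^\circ$. The Frobenius acts $\sigma$-linearly on $M^\circ$. Over $\mathbb K$ we have
$$\langle F\chi,\omega\rangle=\langle\chi,C\omega\rangle^p,\qquad\|C\omega\|\le\|\omega\|^{1/p}.$$

**Proposition 2.6.** *There is a quotient $\Gamma\simeq\mathbb Z^2$ of $\Gamma_0$ such that, after a finite extension of $K$, the $R$-module $M$ has a basis $\chi_1,\dots,\chi_d$ fixed by $F$. Moreover $\beta:=\max_j\|\chi_j\|>1$.*

*Proof:* Start with $\Gamma=\Gamma_0$. All the $L_v$ are nontrivial, so normalizing the special fiber gives an exact sequence, compatible with $F$,
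$$0\to e\Big(\bigoplus_{\text{nodes of }\mathcal Y_k}k\Big)\otimes k[\Gamma]\to M^\circ/\pi\to e\Big(\bigoplus_{\text{components of }\mathcal Y_k}H^1(\mathcal O)\Big)\otimes k[\Gamma]\to0.$$
In each eigenspace, the left term has one generator for each edge outside $\Xi$, and $F$ is semisimple on it. Let $\overline M_1$ be the inverse image of the semisimple part of the right term. The graph $\Xi$ has one more edge than it has vertices. So by 2.4(b) each eigenspace of $\overline M_1$ has rank
$$\sum_v(g_v-1)+\#\mathrm{Vert}(\Xi)+\#\mathrm{Edge}(\mathcal G)-\#\mathrm{Edge}(\Xi)=g-2.$$
Each eigenspace of the quotient by $\overline M_1$ is free of rank one, and $F$ is nilpotent on this quotient.

Since $\sigma-1$ is surjective on $\bar k[\Gamma]$, the module $\overline M_1$ has a basis fixed by $F$ after a finite extension. A fixed vector modulo $\pi$ has a unique fixed lift, namely $\lim F^nm$ for any lift $m$. The fixed vectors of $M^\circ$ therefore span a $\Delta$-stable direct summand $M_1^\circ$ which lifts $\overline M_1$ and has a fixed basis. Put $M_2=M/M_1$. Each of its eigenspaces is free of rank one over $R$.

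By 2.4(a), the linearization of $F$ on $M$ is bijective at every point of $\operatorname{Sp}R$. Hence it is bijective on $M$, and then on $M_2$. Choose generators $m_\pm$ of the $\psi^{\pm1}$-eigenspaces of $M_2$. Then $F^am_\pm=u_\pm m_\pm$ with $u_\pm\in R^\times$. Every unit of $R$ has a dominant monomial, so
$$u_\pm=c_\pm\gamma_\pm(1+\epsilon_\pm),\qquad c_\pm\in K^\times,\quad\gamma_\pm\in\Gamma_0,\quad\|\epsilon_\pm\|<1.$$
Now pass to a quotient $\Gamma\simeq\mathbb Z^2$ of $\Gamma_0\simeq\mathbb Z^4$ in which $\gamma_+$ and $\gamma_-$ are trivial. After a finite extension, the generators
$$m'_\pm=c_\pm^{-1/N}\prod_{i\ge0}\sigma^{ai}(1+\epsilon_\pm)\cdot m_\pm$$
are fixed by $F^a$. Let $\lambda$ run through a basis of $\mathbb F_{p^a}$ over $\mathbb F_p$. The vectors $\sum_{i<a}F^i(\lambda m'_\pm)$ then form a fixed basis of $M_2$.

To lift this basis to fixed vectors of $M$, we must solve finitely many equations $\sigma(x)-x=y$ in $R$. This is possible after a finite extension, since all but finitely many coefficients of $y$ have absolute value less than $1$. The lifts are fixed and do not lie in $M_1$, so they do not lie in $M^\circ$. Thus $\beta>1$. ∎

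Fix this $\Gamma$. Let $\omega_1,\dots,\omega_d$ be the basis of $E$ dual to the $\chi_j$. Then $C\omega_j=\omega_j$, hence $\|\omega_j\|\le1$. If $\omega=\sum c_j\omega_j$ with $c=(c_j)\in\mathbb K\langle\Gamma\rangle^d$, then $C\omega$ has coordinates $\sigma^{-1}(c)$, and
$$\|\omega\|\le\|c\|\le\beta\|\omega\|,\qquad\|C\omega\|\ge\beta^{-1}\|\omega\|^{1/p}.\tag{2}$$

## 3. The limiting form of a tower

In this section we extend scalars to $\mathbb K$, except in the assertion $w\in E^\circ$.

**Proposition 3.1.** *There exist Witt vectors $f\in W(A^0)$ and $\xi\in W(A^1)$, real numbers $Q_n\to\infty$, scalars $t_n\in\mathbb K$ and, after a finite extension of $K$, a nonzero form $w\in E^\circ$, such that:*

*(a) $\delta f=F\xi-\xi$, and $\|f\|_n^{p^n}\le Q_n\le|t_n|$ for large $n$;*

*(b) the forms $C^iw$ lie in $E^\circ$ and are periodic in $i$;*

*(c) each $C^iw$ is the limit in $B^0$ of a subsequence of $t_n^{-1}d_nf$.*

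*Proof: The tower.* Since $M^\circ$ is projective, there is a closed subspace $M_0\subset eA^1$ mapping isometrically onto $M$. We construct $f\in eW(A^0)$ and
$$\xi=\sum_{i\ge0}V^i(e[x_i]),\qquad x_i\in M_0,$$
one coordinate at a time. Let $x_0$ represent a $\chi_j$ of norm greater than $1$. As $\chi_j$ is fixed by $F$, we can solve $\delta f_0=x_0^p-x_0$.

Suppose that $\delta f=F\xi-\xi$ holds in length $n$. Lift $f$ to the $e$-part in length $n+1$. The error $F\xi-\xi-\delta f$ is then $V^n[y]$ with $y\in eA^1$. By Proposition 2.6, $F-1$ is surjective on $M$. So there are $x_n\in M_0$ and $y'\in eA^0$ with $y+x_n^p-x_n=\delta y'$. Add $V^n(e[x_n])$ to $\xi$ and $V^n[y']$ to $f$.

Put $Q_n=\max_{i\le n}\|x_i\|^{p^{n+1-i}}$. Then $Q_0>1$ and $Q_n\ge Q_{n-1}^p$. We have $\|\xi\|_n^{p^{n+1}}\le Q_n$. Since $\delta$ preserves norms, $\|f\|_n^{p^n}\le Q_n$. It follows that
$$\|d_nf\|\le Q_n,\qquad\|d_n\xi\|\le Q_n^{1/p}.$$

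*The size of $d_nf$.* We claim that $\|d_nf\|=Q_n$. Choose $c\in\mathbb K$ with $|c|^{p^{n+1}}=Q_n^{-1}$. In length $n+1$, the vectors $[c]\xi$ and $[c^p]f$ are integral. Their reductions $\bar\xi,\bar f$ satisfy $\delta\bar f=F\bar\xi$, because $|c|<1$.

Suppose that $\|d_nf\|<Q_n$. Then $d_n\bar f=0$ on the smooth locus of the special fiber. Applying $C$ gives $d_i\bar f=0$ for all $i\le n$, and by induction every coordinate of $\bar f$ has zero differential. On a nodal curve over $\bar k$, a function with zero differential is a $p$-th power. So $\bar f=F\bar g$ for some $\bar g$, and $\bar\xi=\delta\bar g$.

Let $i$ be the least index with $\|c^{p^i}x_i\|=1$. The first $i$ coordinates of $\bar\xi$ vanish, hence so do those of $\bar g$. The reduction of $c^{p^i}x_i$ is therefore a coboundary. This contradicts the choice of $M_0$ and proves the claim.

*The limit.* We have $\delta d_nf=-d_n\xi$. By (1), we can write
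$$d_nf=\eta_n+\epsilon_n,\qquad\eta_n\in E,\quad\|\epsilon_n\|\le Q_n^{1/p}.$$
Then $\|\eta_n\|=Q_n$. Since $Cd_n=d_{n-1}$, we also have $\|C\eta_n-\eta_{n-1}\|\le Q_n^{1/p^2}$. Let $c_n\in\mathbb K\langle\Gamma\rangle^d$ be the coordinate vector of $\eta_n$. By (2),
$$\|c_n\|\ge Q_n,\qquad\|c_n-\sigma(c_{n-1})\|\le\beta^pQ_n^{1/p}.$$
Choose $n_0$ such that $\beta^pQ_n^{1/p}<Q_n$ for $n\ge n_0$. Choose $t\in\mathbb K$ with $|t|=\|c_{n_0}\|$. For $n\geq n_0$, put $t_n=t^{p^{n-n_0}}$ and $b_n=c_n/t_n$. Then $\|b_n\|=1$, and $\|b_n-\sigma(b_{n-1})\|$ is less than $1$ and tends to $0$.

Regard the reduction of $b_{n_0}$ as a nonzero vector $b\in\overline{\mathbb F}_p[\Gamma]^d$, using the inclusion $\overline{\mathbb F}_p\subset\mathbb K$. The numbers $r_n=\|b_n-\sigma^{n-n_0}b\|$ are less than $1$ and satisfy
$$r_n\le\max\big(r_{n-1}^p,\ \|b_n-\sigma(b_{n-1})\|\big).$$
So they tend to $0$.

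Enlarge $K$ so that $k$ contains the finitely many coefficients of $b$. Let $w$ be the form with coordinate vector $b$. Since $b$ is periodic under $\sigma$, property (b) holds. Since $\epsilon_n/t_n\to0$, property (c) holds. ∎

## 4. Zeros of combinations of translates

Let $\gamma_1,\gamma_2$ be a basis of $\Gamma$. Choose representatives for the $\Gamma$-orbits of vertices of $\widetilde{\mathcal G}$. For a representative $v$, put $\nu(\gamma_1^m\gamma_2^jv)=m$.

For a form $\omega$ on $\widetilde Y$ and any vertex $v$, let $\operatorname{val}_v(\omega)$ be the least order of $\omega$ along the components of $\widetilde{\mathcal Y}_k$ above $v$. It is finite when $\omega\ne0$, because $\widetilde Y$ is connected. We let $\Gamma$ act so that $\operatorname{val}_{\gamma v}(\gamma\omega)=\operatorname{val}_v(\omega)$. Put
$$\mu_v=\min_i\operatorname{val}_v(C^iw),\qquad s(m)=\min\{\mu_v:\nu(v)\ge m\}.$$
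The integers $\mu_v$ are nonnegative and tend to infinity with $v$. So $s$ is nondecreasing, and $s(m)\to\infty$ as $m\to+\infty$.

**Lemma 4.1.** *The differences $s(m+1)-s(m)$ are bounded.*

*Proof:* We show that a large jump would allow us to cut off a twist of some $C^iw$, producing a form that violates (2). Choose an integer $b\ge1$ with $|\pi|^b<\beta^{-1}$.

Every class in $H^1(\mathcal G,\mathbb Q)$ has a harmonic representative. Hence there is an integer-valued function $h$ on the vertices of $\widetilde{\mathcal G}$, with integer slopes along the edges and zero sum of outgoing slopes at each vertex, such that
$$h(\gamma_1v)=h(v)+\kappa,\qquad h(\gamma_2v)=h(v),\qquad\kappa>0.$$
The sheaf $\mathcal L=\mathcal O(-\sum h(v)X_v)$ on $\widetilde{\mathcal X}$ is invertible and has degree $0$ on each component. It is invariant under $\Gamma$ up to powers of $\pi$, so it descends to $\mathcal X$. The group $\mathcal J(\mathcal O/\pi^{pb})$ is finite. After replacing $h$ by a positive multiple, $\mathcal L$ therefore has a global generator $z$ modulo $\pi^{pb}$.

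Only finitely many vertices satisfy $\mu_v<2b$. Choose a vertex $v_0$ at which $h$ is larger than at all of them. After taking a further multiple of $h$, we have
$$p\big(h(v_0)-h(v)\big)\ge\mu_{v_0}+pb\qquad\text{whenever }\mu_v<2b.\tag{3}$$

Let $m\ge\nu(v_0)$ and suppose that $s(m+1)>s(m)$. Put
$$\tau=\min_{\nu(v)\le m}\big(\mu_v-ph(v)\big),$$
and let $w'=C^iw$ attain this minimum. Let $l$ bound the variation of $\nu$ along an edge. The function $h-\kappa\nu$ is bounded, and $s(m)$ is attained at a vertex with $\nu=m$. Therefore
$$\tau\le s(m)-p\kappa m+O(1),$$
while
$$\mu_v-ph(v)\ge s(m+1)-p\kappa m-O(1)\qquad\text{for }m<\nu(v)\le m+l.$$
Suppose that $s(m+1)-s(m)$ exceeds a suitable constant independent of $m$. Then $\mu_v-ph(v)\ge\tau+pb$ for $m<\nu(v)\le m+l$.

On the complement of the components with $\nu>m+l$, the expression $\pi^{-\tau}z^{-p}w'$ defines a section of $\omega_{\widetilde{\mathcal Y}/\mathcal O}/\pi^{pb}$. It vanishes away from the components with $\nu\le m$, so it extends by zero to $\widetilde{\mathcal Y}$. The extension is supported on finitely many components, is fixed by $e$, and is nonzero modulo $\pi$. By (1), it lifts to a form $\omega\in E^\circ$ with $\|\omega\|=1$.

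We compute $C\omega$ modulo $\pi^b$ at the generic points of the components. Above a vertex with $\nu(v)>m$ it is zero. Above a vertex with $\nu(v)\le m$ it is $\pi^{-\tau/p}z^{-1}Cw'$, whose order is at least $\mu_v-h(v)-\tau/p$. This order is at least $b$. Indeed, if $\mu_v\ge2b$, then
$$p\mu_v-ph(v)-\tau\ge(p-1)\mu_v\ge pb.$$
If $\mu_v<2b$, use (3) and $\tau\le\mu_{v_0}-ph(v_0)$. Thus $\|C\omega\|\le|\pi|^b<\beta^{-1}$, contrary to (2). ∎

The lemma remains true after a finite extension of $K$, which only rescales $s$.

**Proposition 4.2.** *Let $D\subset\widetilde Y$ be a closed disc with coordinate $z$, defined over a finite extension of $K$. There exist $i$ and $\lambda\in\mathbb F_p[\Gamma]$ such that $|\lambda C^iw/dz|$ is not constant on $D(\mathbb K)$.*

*Proof:* We can suppose that $D$ and $z$ are defined over $K$. Let $x_0$ be the point $z=0$, and let $c$ bound the differences in Lemma 4.1. Suppose that all the functions in the statement have constant absolute value.

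For large $T$, at least $T/c-O(1)$ integers $m\ge0$ satisfy $s(m)\le T$ and $s(m)<s(m+1)$. For each of them, $s(m)$ is attained by some $C^iw$ at a vertex $\gamma_1^m\gamma_2^jv$, with $v$ a representative. There are finitely many pairs $(C^iw,v)$. So one pair serves for a set $I$ of at least $\epsilon T$ of these integers, where $\epsilon>0$ is independent of $T$.

For $m\in I$, take the least possible $j$, and put $w_m=\gamma_1^{-m}\gamma_2^{-j}C^iw$. Then
$$\operatorname{val}_v(w_m)=s(m),\qquad\operatorname{val}_{\gamma_2^{j'}v}(w_m)>s(m)\quad(j'<0),$$
$$\operatorname{val}_u(w_m)\ge s(m+\nu(u))\ge s(m)-c|\nu(u)|\quad\text{for every vertex }u.$$

Fix an integer $n>[k:\mathbb F_p]/\epsilon$. Consider a combination
$$\omega=\sum_{m\in I}\ \sum_{0\le j<n}\lambda_{m,j}\,\gamma_2^jw_m,\qquad\lambda_{m,j}\in\mathbb F_p\text{ not all zero}.$$
Let $(m,j)$ be the first pair, in lexicographic order, with $\lambda_{m,j}\ne0$. The values $s(m')$ for $m'\in I$ are strictly increasing, so the corresponding term dominates all the others at $\gamma_2^jv$. Hence $\pi^{-s(m)}\omega$ belongs to the set $\mathcal K$ of $K$-rational forms on $\widetilde Y$ such that:

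- $\operatorname{val}_u\ge-c|\nu(u)|$ for every vertex $u$;
- $\operatorname{val}_u=0$ for at least one vertex $u=\gamma_2^{j'}v'$, with $0\le j'<n$ and $v'$ a representative.

The set $\mathcal K$ does not depend on $T$. It is compact for uniform convergence on affinoids. Indeed, on a quasi-compact formal open subscheme and modulo a power of $\pi$, its elements come from the sections of one coherent sheaf on a proper scheme over a finite ring, namely a finite union of thickened components. Only finitely many restrictions can thus occur. The defining conditions are closed, and $\mathcal K$ is complete.

The supremum norm on $D$ is continuous on $\mathcal K$, and it does not vanish there because $\widetilde Y$ is connected. So it lies between two positive constants. By our assumption, the supremum of $|\omega/dz|$ is attained at $x_0$. The valuation of $(\omega/dz)(x_0)\in K$ therefore differs from $s(m)$ by at most an integer $c_n$ independent of $T$.

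Evaluation at $x_0$ thus gives an injective $\mathbb F_p$-linear map
$$\mathbb F_p^{\,I\times[0,n)}\longrightarrow\pi^{-c_n}\mathcal O/\pi^{T+c_n+1}\mathcal O.$$
Hence $n\epsilon T\le[k:\mathbb F_p](T+2c_n+1)$. This is false for large $T$. ∎

## 5. Stable models of étale covers

**Theorem 5.1.** *Let $X/K$ be non-isotrivial of genus at least $2$. Every nonempty open subset $U\subset X_{\mathbb K}^{\rm an}$ meets the image of $\Sigma(Z)$ for some connected étale Galois cover $Z\to X_{\mathbb K}$.*

*Proof:* Skeleta map onto supersets of skeleta under Galois covers. So we may replace $X$ by a cover, and we need not insist that $Z$ be Galois over $X$. We can therefore use the constructions of Sections 2–4.

Choose a closed disc $D\subset\widetilde Y$ above $U$, defined over a finite extension of $K$ and contained in the formal fiber of a closed point. It lies in $U_1$ or $U_2$, and it embeds in every quotient of $\widetilde Y$ by a subgroup of $\Gamma$.

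By Proposition 4.2, there are $i$, $\lambda$, points $x,x'\in D(\mathbb K)$ and $\theta\in|\mathbb K^\times|$ such that $|\lambda C^iw/dz|$ is less than $\theta$ at $x$ and greater than $\theta$ at $x'$. Lift $\lambda$ to $\mathbb Z[\Gamma]$. By Proposition 3.1, we can choose $n$ so that
$$\Big|\frac{d_n(\lambda f)}{dz}(x)\Big|<\rho^{-1}<\Big|\frac{d_n(\lambda f)}{dz}(x')\Big|,\qquad\rho:=\frac1{\theta|t_n|}\le Q_n^{-1/2}.\tag{4}$$

For a subgroup $\Gamma'\subset\Gamma$ of finite index, put
$$f'=\sum_{\gamma\in\Gamma'}\gamma\lambda f,\qquad\xi'=\sum_{\gamma\in\Gamma'}\gamma\lambda\xi,$$
in length $n+1$. These sums converge on affinoids, because the coordinates of $f$ and $\xi$ tend to zero at infinity. They are invariant under $\Gamma'$. They satisfy $\delta f'=F\xi'-\xi'$ and $\|f'\|_n^{p^n}\le Q_n$.

The two torsors $Fy-y=f'$ therefore glue to a $\mathbb Z/p^{n+1}$-torsor on $Y'=\widetilde Y/\Gamma'$. The curve $Y'$ is a finite étale cover of $X$, and the torsor is algebraic by GAGA.

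Take $\Gamma'=m\Gamma$ with $m$ large. Then (4) also holds for $f'$ in place of $\lambda f$. By Lemma 1.2, the torsor splits over $D(x,\rho)$ but not over $D(x',\rho)$. Let $Z$ be one of its connected components. By Lemma 1.1, $\Sigma(Z)$ meets the inverse image of $D$. ∎

The passage from density to arbitrary points follows [Lep].

**Corollary 5.2.** *For every point $x\in X_{\mathbb K}^{\rm an}$ of type $2$, there is an étale Galois cover $Z$ such that every point above $x$ is a vertex of $\Sigma(Z)$. These vertices can be taken of positive genus.*

*Proof:* Choose three open discs $B_1,B_2,B_3$ which are distinct components of $X^{\rm an}_{\mathbb K}\setminus\{x\}$. By Theorem 5.1, one Galois cover $Z$ has a skeleton whose image meets all three. By symmetry, $\Sigma(Z)$ meets every component of their inverse images.

Let $y$ lie above $x$. If $y$ is not a vertex, then all but at most two of the directions at $y$ are open discs disjoint from $\Sigma(Z)$. One such disc would contain a component of the inverse image of some $B_i$, which is impossible. A further $\ell$-cover, as in Lemma 2.1, makes the genus positive. ∎

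**Theorem 5.3.** *Let $S$ be a Dedekind scheme of characteristic $p$, with function field $K$ and finite residue fields at closed points. Let $(X,P)$ be a marked curve over $K$ with $2g(X)-2+|P|>0$. Then conditions (1) and (2) of Theorem 0.1 are equivalent.*

*Proof:* Suppose that $(X,P)$ is isotrivial. Its geometric tame covers come from $\overline{\mathbb F}_p$, so their stable models have irreducible fibers. They cannot dominate a model with a reducible fiber, and such models exist by blowing up.

Suppose that $(X,P)$ is not isotrivial. After a finite separable extension, choose a Galois cover $X'\to X$ of degree prime to $p$, with branch locus exactly $P$ and $g(X')\ge2$. If $X'$ came from $\overline{\mathbb F}_p$, so would its automorphisms, and hence $(X,P)$. Thus $X'$ is not isotrivial.

Given $\mathcal X$, choose a model of $X'$ dominating it. After a further finite separable extension, this model has a stable hull $\mathcal X'$ ([Liu], Theorem 2.3). Only finitely many fibers of $\mathcal X'$ are singular. Their components define finitely many points of type $2$ over completions of $K$, which are local fields. Apply Corollary 5.2 to these points.

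The geometric fundamental group of $X'$ is topologically finitely generated, and is invariant under algebraically closed extensions of scalars. So all the covers obtained are dominated by one cover $Y\to X'$ corresponding to a characteristic open subgroup. This cover is Galois over $X$ and isomorphic to all its conjugates over $K$. After a finite separable extension, it is defined together with its automorphisms, and $Y$ has a stable model $\mathcal Y$.

Let $G=\operatorname{Gal}(Y/X')$. Every component of a singular fiber of $\mathcal X'$ appears in $\mathcal Y/G$, at every place of the extended field. The smooth fibers appear too, because they have positive genus. Consequently the graph of $\mathcal Y/G\dashrightarrow\mathcal X'$ is finite and birational over the normal scheme $\mathcal Y/G$. This map is therefore a morphism, and $\mathcal Y$ dominates $\mathcal X$. ∎

**Remark 5.4.** The finiteness of the residue field is essential to the count in Proposition 4.2. We do not know whether Theorem 5.1 holds for every non-isotrivial curve over $\overline{\mathbb F}_p((t))$.

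## 6. Recovering the Berkovich space

Let $K$ again be a local field of characteristic $p$. For a curve $X/K$, put $\widehat X=\varprojlim Y^{\rm an}$, where $Y$ runs through the finite étale covers of $X_{\mathbb K}$ inside a fixed universal cover. The group $\pi_1(X)$ acts on $\widehat X$. The quotient is $X^{\rm an}$, and the stabilizers are the decomposition groups. The next proof adapts the argument of [Lep] for tempered fundamental groups.

**Theorem 6.1.** *Let $X_1/K_1$ and $X_2/K_2$ be non-isotrivial curves of genus at least $2$ over local fields of characteristic $p$. Every isomorphism $\alpha:\pi_1(X_1)\to\pi_1(X_2)$ induces an $\alpha$-equivariant homeomorphism $\widehat X_1\to\widehat X_2$.*

*Proof: Geometric and inertia subgroups.* The group $G_K$ has no nontrivial topologically finitely generated closed normal subgroup $H$. Suppose first that $p$ divides the order of $H$. Then for some open subgroup $U$, the group $H\cap U$ has nontrivial image in the maximal pro-$p$ quotient of $U$. This quotient is free of infinite rank, so it has no nontrivial finitely generated closed normal subgroup, a contradiction. If $p$ does not divide the order of $H$, then $H$ injects into the tame quotient and centralizes wild inertia. By Artin–Schreier theory, the tame quotient acts faithfully on the abelianization of wild inertia. So $H=1$.

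Thus $\alpha$ preserves the geometric fundamental groups, and induces $G_{K_1}\simeq G_{K_2}$. For an open subgroup of $G_K$, the prime-to-$p$ torsion of the abelianization determines the size of the residue field. Hence inertia is preserved too.

*Graphs.* Fix a prime $\ell\ne p$. Let $Y_1$ be a geometric cover whose group is normal in $\pi_1(X_1)$, and let $Y_2$ correspond to it under $\alpha$. We use Mochizuki's theorem ([Moc], Corollary 2.7(iii)). It says that an isomorphism between the geometric pro-$\ell$ fundamental groups of two projective curves with stable reduction, compatible with the outer actions of inertia, comes from an isomorphism of their dual graphs of groups. We obtain an equivariant isomorphism $\alpha_Y$ of dual graphs which matches the vertex groups.

We keep only covers whose dual graphs have no loops or multiple edges. They are cofinal, as one sees from the mod $3$ homology cover of a graph.

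For $Z\to Y$ in this system, a vertex $z$ lies above a vertex $y$ exactly when the vertex group of $z$ maps onto an open subgroup of a vertex group of $y$. Indeed, the vertex groups are the pro-$\ell$ decomposition groups of the vertices. They have no abelian open subgroup, and those of distinct vertices are incommensurable ([Moc], Proposition 1.2). The pro-$\ell$ decomposition group of any other point is procyclic. Hence $\alpha_Z$ and $\alpha_Y$ are compatible on vertices.

*Passage to the limit.* Put $G=\operatorname{Gal}(Z/Y)$. An automorphism reversing an annulus has a fixed point, so $G$ reverses no edge. The graph $\Sigma(Z)/G\subset Y^{\rm an}$ is obtained from $\Sigma(Y)$ by subdividing edges and attaching trees. An edge of $\Sigma(Y)$ is the unique simple path between its ends that meets no other vertex of $\Sigma(Y)$. So $\alpha_Z$ matches the subdivision points on corresponding edges, in order.

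By Corollary 5.2, as $Z$ varies, these subdivision points exhaust the points of type $2$ on each edge. They are dense. Hence the resulting bijection extends uniquely to a homeomorphism $\Sigma(Y_1)\to\Sigma(Y_2)$. These homeomorphisms are equivariant. They commute with the maps $\Sigma(Z)\to\Sigma(Y)$ given by projection followed by retraction, since they do so on points of type $2$.

Finally, $Y^{\rm an}$ is the inverse limit of the skeleta of its semi-stable models. By Corollary 5.2, the graphs $\Sigma(Z)/G$ are cofinal among them. The continuous surjection $\widehat X\to\varprojlim\Sigma(Z)$ of compact Hausdorff spaces is therefore injective, hence a homeomorphism. The theorem follows. ∎

**Remark 6.2.** Theorem 6.1 recovers a topological space with a group action. It does not assert that $X_1$ and $X_2$ are isomorphic up to Frobenius twist. For conditional results on that question over local fields, see [HY].

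## References

[And] G. Anderson, *$t$-motives*, Duke Math. J. 53 (1986).

[BL] S. Bosch, W. Lütkebohmert, *Stable reduction and uniformization of abelian varieties II*, Invent. Math. 78 (1984).

[BR] M. Baker, J. Rabinoff, *The skeleton of the Jacobian, the Jacobian of the skeleton, and lifting meromorphic functions from tropical to algebraic curves*, Int. Math. Res. Not. (2015).

[HY] Y. Hoshi, Y. Yang, *The arithmetic fundamental groups of curves over local fields*, preprint RIMS-1989 (2025).

[Lep] E. Lepage, *Resolution of nonsingularities for Mumford curves*, Publ. RIMS 49 (2013), 861–891.

[Liu] Q. Liu, *Stable reduction of finite covers of curves*, Compositio Math. 142 (2006), 101–118.

[Moc] S. Mochizuki, *A combinatorial version of the Grothendieck conjecture*, Tohoku Math. J. 59 (2007), 455–479.

[MT] S. Mochizuki, S. Tsujimura, *Resolution of nonsingularities, point-theoreticity, and metric-admissibility for $p$-adic hyperbolic curves*, preprint, version of March 2024.

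[PS] F. Pop, M. Saïdi, *On the specialization homomorphism of fundamental groups of curves in positive characteristic*, MSRI Publ. 41 (2003).

[Ray1] M. Raynaud, *Sections des fibrés vectoriels sur une courbe*, Bull. Soc. Math. France 110 (1982).

[Ray2] M. Raynaud, *$p$-groupes et réduction semi-stable des courbes*, The Grothendieck Festschrift III (1990).

[Ray3] M. Raynaud, *Sur le groupe fondamental d'une courbe complète en caractéristique $p>0$*, Proc. Sympos. Pure Math. 70 (2002).

[Ser] J.-P. Serre, *Sur la topologie des variétés algébriques en caractéristique $p$*, Symposium internacional de topología algebraica, Mexico (1958).

[Tam1] A. Tamagawa, *On the tame fundamental groups of curves over algebraically closed fields of characteristic $>0$*, MSRI Publ. 41 (2003).

[Tam2] A. Tamagawa, *Finiteness of isomorphism classes of curves in positive characteristic with prescribed fundamental groups*, J. Algebraic Geom. 13 (2004), 675–724.

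[Tam3] A. Tamagawa, *Resolution of nonsingularities of families of curves*, Publ. RIMS 40 (2004), 1291–1336.
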